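\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{On the continuity of the condensate and the nature of the blow up for the Nordheim equation for bosons.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We prove that every weak solution of the isotropic, spatially homogeneous Nordheim equation for bosons is H\"older continuous at zero energy. At positive times, the number of particles with energy in $(0,s]$ is at most $Cs^\kappa$, and the mass of the condensate is a $\kappa$-H\"older function of time. The exponent $\kappa>0$ is universal, and the initial datum enters $C$ only through its mass and energy. In particular, a bounded solution which blows up has no Dirac mass at the blow-up time, and the condensate emerges continuously from zero, as predicted in the physical literature.

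\section{Introduction.}

This paper is concerned with the way in which a Bose--Einstein condensate appears in the solutions of the Nordheim equation \cite{Nor}, the kinetic equation of a dilute gas of bosons. For a homogeneous and isotropic gas, the occupation number $f(t,x)$ of the states with energy $x$ satisfies, in suitable units,
\begin{equation}\label{eq}
\partial_tf_1=\iint\frac{\min_{1\le j\le4}\sqrt{x_j}}{\sqrt{x_1}}
\big[f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4)\big]\,dx_3\,dx_4 .
\end{equation}
Here $f_j=f(t,x_j)$, and the integral is over the region where $x_3$, $x_4$ and $x_2=x_3+x_4-x_1$ are positive. The energy distribution of the particles is the measure $g_t=\sqrt x\,f(t,x)\,dx$.

X.~Lu constructed global weak solutions for which $g_t$ is a general measure on $[0,\infty)$, and studied their convergence to equilibrium \cite{Lu1,Lu2}. The condensate of such a solution is
\[
n(t)=g_t(\{0\}).
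\]
Escobedo and Vel\'azquez proved that bounded solutions can blow up and develop a condensate in finite time \cite{EV1}, and that this happens for all supercritical data \cite{EV2}. Further condensation criteria are due to Lu \cite{Lu3,Lu4}. The convergence of $n(t)$ to its equilibrium value, also for more general cross sections, was obtained by Cai and Lu \cite{CL1,CL2} and by Luo and Liu \cite{LL}. Lower bounds for the rate of blow up are given in \cite{BV}.

These results show that a singularity forms, but they do not say how strong it is. The physical literature makes a precise prediction on this point (cf. \cite{Sv,ST,LLPR,JPR,Sp}). Near the blow-up time $T$ the solution should behave like
\[
f(t,x)\approx(T-t)^{-\beta\nu}\,\Phi\Big(\frac{x}{(T-t)^\beta}\Big),\qquad \beta=\frac1{2(\nu-1)},
\]
and should leave behind the singularity $f(T,x)\approx x^{-\nu}$. The collapsing core has a mass of order $(T-t)^{\beta(3/2-\nu)}$. Imposing conservation of this mass would give $\nu=3/2$, and a finite fraction of the gas would then condense at the single instant $T$. The prediction is instead a self-similarity of the second kind, with $\nu<3/2$; the numerical value is $\nu\approx1.23$. In that case there is no condensate at the time $T$, and $n$ grows from zero like a power of $t-T$. This picture is recalled in \cite[Section 10]{EV1}, and it is the starting hypothesis of \cite{EV3}. To our knowledge, it has not been proved that $n(T)=0$. It is known that $e^{ct}n(t)$ is nondecreasing for a suitable $c$, but this does not exclude upward jumps.

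We prove here that there is a universal exponent $\kappa>0$ such that every weak solution satisfies
\begin{equation}\label{intro}
g_t((0,s])\le Cs^\kappa,\qquad |n(t)-n(t')|\le C|t-t'|^\kappa
\end{equation}
for times bounded away from zero. The initial datum is an arbitrary measure with finite mass and energy, and self-similarity is not assumed. Thus the condensate never jumps, and no blow up carries mass to the origin at the blow-up time. The estimate also shows that the condensate is stable under weak convergence of solutions. Once it is known that mass accumulates near the origin, as in \cite{Lu2,EV2}, condensation in finite time follows from \eqref{intro} in one line.

The proof is an improvement of oscillation in the style of De Giorgi, applied to
\begin{equation}\label{m}
m(t,s)=\int\varphi_s\,dg_t,\qquad \varphi_s(x)=\Big(1-\frac xs\Big)_+,\qquad m(t,0)=n(t).
\end{equation}
This function increases with $s$ and, up to a small correction, with $t$. Suppose that its oscillation in a cylinder $[T-\tau,T]\times[0,s]$ is $\Delta$. If little mass has reached the small energies at the time $T-\tau$, an upper bound for the flux shows that a fixed fraction of $\Delta$ is still outside them at the time $T$. The supremum of $m$ in a smaller cylinder is then lower. Otherwise we follow the mass towards the origin. If it arrives there, the infimum of $m$ is higher.

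There is a third possibility, which is the main difficulty. Transfer to lower energies is stimulated by the particles already present there, so the mass can stall at some scale if the scales below are almost empty. Estimates which treat each scale separately allow a delay which grows with $\log(1/s)$, and this is too long to give \eqref{intro}. We use instead a minimum principle. A pointwise lower bound for $f$ near the origin is almost preserved by the equation, and stalled mass amplifies it exponentially. This lower bound is passed on from each scale to the next. As it cannot exceed the available mass, the stalls account for at most a fixed proportion of the scales.

Several ingredients come from earlier work. The positivity of the cubic term on convex test functions is that of \cite{EV1,Lu3}. The method of following the mass through dyadic scales, with summable times and losses, is used in \cite{EV1,Lu3,CL1}. The quadratic term supplies the first particles at low energy, as in \cite[Section 5]{EV2}, and the amplification of this seed at one scale is estimated in \cite{LL}. The length of our cylinders depends on the solution, as in DiBenedetto's intrinsic scaling \cite{DB}. The first two alternatives resemble the argument of Cardaliaguet and Silvestre for Hamilton--Jacobi equations \cite{CS}. What is added here is the minimum principle for measure solutions and the iteration which uses it to pay for the stalls.

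We do not determine the best $\kappa$, and the value given by the proof is very small. We prove neither the existence of the profile $\Phi$ nor the uniqueness of weak solutions, and isotropy is used throughout.

The paper is organized as follows. Section 2 fixes the notions of solution, and Section 3 states the results. Section 4 gives upper and lower bounds for the transfer of mass. Section 5 proves the minimum principle. The decay of the oscillation is obtained in Section 6 and iterated in Section 7. Section 8 derives the consequences for blow up and condensation.

\section{Weak and mild solutions.}

\subsection{Weak solutions.}

We use the formulation of \cite{Lu3,CL1}. For $x,y,z\ge0$ let $x_*=(y+z-x)_+$, and put
\[
W(x,y,z)=\frac{\min\{\sqrt x,\sqrt y,\sqrt z,\sqrt{x_*}\}}{\sqrt{xyz}}\qquad\text{if }xyz>0 .
\]
On the boundary, $W(0,y,z)=(yz)^{-1/2}$ if $y,z>0$, and $W(x,0,z)=W(x,z,0)=(xz)^{-1/2}$ if $z>x>0$. At the other boundary points $W=0$. Define
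\begin{align*}
\cK[\psi](x,y,z)&=W(x,y,z)\big(\psi(x)+\psi(x_*)-\psi(y)-\psi(z)\big),\\
\cJ[\psi](y,z)&=\frac12\int_0^{y+z}\cK[\psi](x,y,z)\sqrt x\,dx .
\end{align*}
For $\psi\in C_c^\infty([0,\infty))$, the functions $\cK[\psi]$ and $\cJ[\psi]/(1+\sqrt y+\sqrt z)$ are bounded (cf. \cite[Section 1]{CL1}).

\begin{definition}\label{weak}
Let $M,E>0$. A weak solution with mass $M$ and energy at most $E$ is a weakly continuous family $(g_t)_{t\ge0}$ of nonnegative measures on $[0,\infty)$ such that $\int dg_t=M$, $\int x\,dg_t\le E$ and
\begin{equation}\label{wf}
\frac d{dt}\int\psi\,dg_t=\iint\cJ[\psi]\,dg_t\,dg_t+\iiint\cK[\psi]\,dg_t\,dg_t\,dg_t
\end{equation}
in the sense of distributions in $t$, for every $\psi\in C_c^\infty([0,\infty))$.
\end{definition}

For every initial measure with finite mass and energy there is such a solution, with constant energy (\cite[Theorem 2]{Lu1}; the equivalence of the formulations is proved in the Appendix of \cite{CL1}). We will not need the energy to be constant, nor any entropy inequality.

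\subsection{Mild solutions and their continuations.}

Suppose that $f_0\ge0$, $f_0\not\equiv0$, and that $(1+x)^\gamma f_0$ is bounded for some $\gamma>3$. By \cite[Theorem 3.4 and Lemma 3.13]{EV1}, equation \eqref{eq} has a unique mild solution $f$ on a maximal interval $[0,T_{\max})$. It is bounded on compact subintervals, it conserves mass and energy, and $g_t=\sqrt xf\,dx$ satisfies \eqref{wf}. If $T_{\max}<\infty$, then $\|f(t,\cdot)\|_\infty$ is unbounded as $t\to T_{\max}$.

In that case $g_t$ has a weak limit as $t\to T_{\max}$, because the right-hand side of \eqref{wf} is bounded. This limit has the same mass, because the energy is bounded. Restarting from it we obtain a weak solution on $[0,\infty)$. Any weak solution which agrees with $\sqrt xf\,dx$ for $t<T_{\max}$ will be called a \emph{continuation} of $f$.

\section{Statements of the main results.}

\subsection{H\"older estimate at zero energy.}

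\begin{theorem}\label{main}
There is a number $\kappa\in(0,1)$ with the following property. For all $M,E,t_0>0$ there is $C=C(M,E,t_0)$ such that every weak solution with mass $M$ and energy at most $E$ satisfies
\begin{align}
g_t((0,s])&\le Cs^\kappa&&\text{for } t\ge t_0,\ s>0,\label{A}\\
|n(t)-n(t')|&\le C|t-t'|^\kappa&&\text{for } t,t'\ge t_0 .\label{B}
\end{align}
\end{theorem}

\begin{remark}
The Planck distributions show that \eqref{A} fails for $\kappa>1/2$. The numerical value of $\nu$ suggests that it fails for $\kappa>0.27$. The quadratic terms of \eqref{eq} are essential: without them every Dirac mass $M\delta_x$ is stationary, and \eqref{A} is false.
\end{remark}

\subsection{Absence of condensate at the blow-up time.}

\begin{theorem}\label{blow}
Let $f$ be a mild solution with $T=T_{\max}<\infty$, and let $g$ be any continuation of $f$, with mass $M$ and energy at most $E$. Then
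\[
g_T(\{0\})=0 .
\]
Moreover, there is $C=C(M,E,T)$ such that
\begin{align*}
g_t([0,s])&\le Cs^\kappa&&\text{for } T/2\le t\le T,\ s>0,\\
n(t)&\le C(t-T)^\kappa&&\text{for } t\ge T .
\end{align*}
In particular, if $g_T\ge c\,x^{-\nu}\sqrt x\,dx$ near the origin for some $c>0$, then $\nu\le3/2-\kappa$.
\end{theorem}

By \cite{EV2}, this applies to every mild solution with supercritical mass and energy.

\subsection{Stability and formation of the condensate.}

The mass of an atom is not continuous under weak convergence of measures. Along solutions it is.

\begin{theorem}\label{stab}
Let $g$ and $g^k$, $k\ge1$, be weak solutions with mass $M$ and energy at most $E$.
\begin{itemize}
\item[(a)] If $g_t^k\to g_t$ weakly for every $t>0$, then $g^k_t(\{0\})\to g_t(\{0\})$, locally uniformly in $t>0$.
\item[(b)] If $t_k\to\infty$ and $g_{t_k}$ converges weakly to a measure $g_\infty$, then $n(t_k)\to g_\infty(\{0\})$.
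\item[(c)] With $L_0=2(M+\sqrt{ME})$ and $C$ as in Theorem \ref{main},
\[
n(t)\ge\tfrac12e^{-L_0t}g_0([0,s/2])-Cs^\kappa\qquad\text{for } t\ge t_0,\ 0<s\le1 .
\]
\end{itemize}
\end{theorem}

\section{Transfer of mass formula.}

From now on $g$ is a weak solution with mass $M$ and energy at most $E$, and $L_0=2(M+\sqrt{ME})$. We often omit the variable $t$.

The function $\sqrt x\,W(x,y,z)$ is invariant under $x\mapsto y+z-x$ on $(0,y+z)$. It vanishes for $x>y+z$, and it is at most $(y\vee z)^{-1/2}$. Hence
\begin{equation}\label{quad}
\iint\cJ[\psi]\,dg\,dg=\int\psi\,G\,dx-\int\psi\,L\,dg,
\end{equation}
where
\begin{equation}\label{GL}
\begin{split}
G(x)&=\sqrt x\iint W(x,y,z)\,dg(y)\,dg(z)\le M^2\sqrt{2/x},\\
L(y)&=\iint W(x,y,z)\sqrt x\,dx\,dg(z)\le2\big(M\sqrt y+\sqrt{ME}\big).
\end{split}
\end{equation}
In particular $L\le L_0$ on $[0,1]$.

The rate at which the particles above the energy $s$ feed those below will be measured by
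\[
P(t,s)=\iint_{\{y,z\ge s,\ |y-z|\le s/4\}}\frac{dg_t(y)\,dg_t(z)}{\sqrt{yz}}\le\frac{M^2}s .
\]
If $\lambda>s$, we can divide $[s,\lambda]$ into at most $4\lambda/s$ intervals of length at most $s/4$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{CS}
P(t,s)\ge\frac{s}{4\lambda^2}\,g_t([s,\lambda])^2 .
\end{equation}

\begin{proposition}\label{flux}
For $0<s\le1$ the function $m(\cdot,s)$ in \eqref{m} is Lipschitz, and for a.e.\ $t$
\begin{align}
\partial_tm(t,s)&\ge\tfrac14\,g_t([0,s/2])\,P(t,s)-L_0\,m(t,s),\label{low}\\
\partial_tm(t,s)&\le\frac4s\,B_0B_1B_2+3M^2,\label{up}
\end{align}
where
\begin{gather*}
B_0=\int\min\big\{1,\sqrt{s/x}\big\}\,dg_t,\qquad
B_1=\int\min\big\{\sqrt{x/s},\sqrt{s/x}\big\}\,dg_t,\\
B_2=\int_{(s/2,\infty)}\sqrt{s/x}\,dg_t .
\end{gather*}
\end{proposition}

\begin{proof}
The cubic term in \eqref{wf} equals $\frac13\iiint H\,dg\,dg\,dg$, where $H$ is the symmetric function
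\[
H=\cK[\psi](x,y,z)+\cK[\psi](y,x,z)+\cK[\psi](z,x,y).
\]
Let $x\le y\le z$ and $\xi=x+y-z$. If $y=0$, then $H=0$. Otherwise
\begin{align*}
\sqrt{yz}\,H={}&\psi(z+y-x)+\psi(z-y+x)-2\psi(z)\\
&+\sqrt{\xi/x}\,\big(\psi(z)+\psi(\xi)-\psi(x)-\psi(y)\big),
\end{align*}
where the second line is present only if $\xi>0$. For $\psi(x)=(s-x)_+$ this becomes
\begin{equation}\label{H}
\sqrt{yz}\,H_s=\big(y-x-|z-s|\big)_++\one_{\xi>0}\sqrt{\xi/x}\,\big(\min\{s-\xi,\,z-y,\,z-s\}\big)_+ .
\end{equation}
The first term is at most $\min\{y,s\}$, and it vanishes unless $x<s$ and $z>s/2$. The second vanishes unless $0<\xi<s<z$. In that case $z-y<x\le y$ and $\xi\le\min\{x,s\}$, so it is at most $\min\{1,\sqrt{s/x}\}\min\{y,s\}$. Therefore
\begin{equation}\label{Hb}
0\le H_s\le2\min\big\{1,\sqrt{s/x}\big\}\min\big\{\sqrt{y/s},\sqrt{s/y}\big\}\sqrt{s/z}\;\one_{z>s/2}.
\end{equation}

In particular $H_s$ is bounded, and at each point it is continuous in $s$. We use in \eqref{wf} smooth averages of $(r-x)_+$ over $r$ near $s$, and pass to the limit by dominated convergence. This gives
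\[
\partial_tm(t,s)=\frac1{3s}\iiint H_s\,dg\,dg\,dg+\int\varphi_sG\,dx-\int\varphi_sL\,dg .
\]
Now \eqref{up} follows from \eqref{Hb} and \eqref{GL}, since there are six orderings of the variables. To obtain \eqref{low}, keep only the triples in which one variable is at most $s/2$, while the other two are at least $s$ and differ by at most $s/4$. There are three positions for the small variable, and \eqref{H} gives $\sqrt{yz}\,H_s\ge s/4$ on these triples.
\end{proof}

\section{A pointwise lower estimate for small energies.}

\begin{definition}
A measure $g$ has a \emph{floor} $(A,s)$ if $g\ge A\varphi_s(x)\sqrt x\,dx$.
\end{definition}

A floor $(A,s)$ is also a floor $(A',s')$ if $A'\le A$ and $s'\le s$. The purpose of this Section is to prove the following minimum principle.

\begin{proposition}\label{floor}
Let $0<s\le1$. Let $A\ge0$ be a Lipschitz function on $[t_1,t_2]$ such that, a.e.,
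\begin{equation}\label{ode}
A'\le\Big(\tfrac13P(t,s)-8A\sqrt s\,g_t([0,2s])-L_0\Big)A+P(t,s).
\end{equation}
If $g_{t_1}$ has a floor $(A(t_1),s)$, then $g_t$ has a floor $(A(t),s)$ for all $t\in[t_1,t_2]$.
\end{proposition}

The nonlinear loss in \eqref{ode} is proportional to $A^2$. Thus a low floor is hardly damaged by the rest of the solution, however singular this may be. The reason is that two particles with energies $p,q$ act on the floor through a symmetric exchange and a nonnegative potential. We begin by describing this action.

Let $p,q\ge0$ with $p\vee q>0$, and write $u=|p-q|$. For $x>0$ put
\[
c(x)=\frac{\min\{\sqrt x,\sqrt p,\sqrt q\}}{\sqrt{pq}},\qquad e(x)=\sqrt x\,W(x,p,q),
\]
with $c(x)=(p\vee q)^{-1/2}$ if $pq=0$. For $x\le0$ let $c(x)=0$. Then $c$ is nondecreasing, $c\le(p\vee q)^{-1/2}$, and equality holds for $x>p\wedge q$. Also $e(x)=c(x)$ for $0<x<p\vee q$, and
\begin{equation}\label{Wc}
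\sqrt x\,W(p,x,q)=\begin{cases}c(x)&\text{if }p\le q,\\ c(x-u)&\text{if }p>q.\end{cases}
\end{equation}
For a function $v$ on $(0,\infty)$ define
\[
\cB_{pq}v(x)=c(x)\big[v(x+u)-v(x)\big]+c(x-u)\big[v(x-u)-v(x)\big]+e(x)v(x).
\]

\begin{lemma}\label{Blem}
(a) If $0<x<s$ and $x\ne p\vee q$, then $\cB_{pq}\varphi_s(x)\ge0$. If in addition $p,q\ge s$ and $u\le s/4$, then
\[
\cB_{pq}\varphi_s(x)\ge\frac{\sqrt x\,\varphi_s(x)}{3\sqrt{pq}} .
\]
(b) Let $\ell$ be measurable, with $0\le\ell\le A\varphi_s$, and with $\ell=A\varphi_s$ outside a measurable set $\cU\subset(0,\infty)$. Let $\zeta$ be nondecreasing, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Then
\[
\int_\cU\zeta\,\big(\varphi_s\,\cB_{pq}\ell-\ell\,\cB_{pq}\varphi_s\big)\,dx\ge-A\sqrt{2\delta}.
\]
\end{lemma}

\begin{proof}
(a) If $x>p\vee q$, then $c(x-u)=c(x)$, and the claim follows from the convexity of $\varphi_s$. If $x<p\vee q$, then $e(x)=c(x)$ and
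\[
\cB_{pq}\varphi_s(x)=c(x)\varphi_s(x+u)+c(x-u)\big[\varphi_s(x-u)-\varphi_s(x)\big]\ge0 .
\]
For $p,q\ge s$ this expression equals $(pq)^{-1/2}\big[\sqrt x\,\varphi_s(x+u)+\sqrt{(x-u)_+}\,u/s\big]$. If $u\le(s-x)/2$, then $\varphi_s(x+u)\ge\varphi_s(x)/2$. If $(s-x)/2<u\le s/4$, then $x>s/2$, so that $x-u\ge x/2$ and $u/s\ge\varphi_s(x)/2$. The bound follows in both cases.

(b) Let $\Theta(x)=\varphi_s(x)\ell(x+u)-\ell(x)\varphi_s(x+u)$. Then
\[
\varphi_s\,\cB_{pq}\ell-\ell\,\cB_{pq}\varphi_s=c(x)\Theta(x)-c(x-u)\Theta(x-u).
\]
After a translation in the second term, the integral to be estimated is
\begin{align*}
&\int_0^\infty c(x)\Theta(x)\,\zeta(x)\big[\one_\cU(x)-\one_\cU(x+u)\big]\,dx\\
&\qquad+\int_0^\infty c(x)\Theta(x)\,\big[\zeta(x)-\zeta(x+u)\big]\one_\cU(x+u)\,dx .
\end{align*}
If $x\in\cU$ and $x+u\notin\cU$, then $\Theta(x)\ge0$. In the opposite case $\Theta(x)\le0$. So the first integral is nonnegative. The second vanishes if $u=0$. If $u>0$ we have $|\Theta|\le A$, $c\le u^{-1/2}$, and $\int_0^\infty[\zeta(x+u)-\zeta(x)]\,dx\le\min\{u,2\delta\}\le\sqrt{2\delta u}$.
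\end{proof}

Collisions involving two particles of very small energy can have an infinite total rate. We separate them from the others.

\begin{lemma}\label{split}
Let $\delta>0$ and $0<\eta\le\delta/8$, and let $f_t$ denote the measure $x^{-1/2}g_t$ on $(0,\infty)$. In the sense of distributions on $x>\delta/2$,
\begin{equation}\label{away}
\partial_tg=\cD f+R,\qquad R=\Gamma+Vg+G\,dx-Lg .
\end{equation}
Here
\begin{align*}
\cD v(x)&=\iint_{\{0<p\vee q<\eta\}}\frac{v(x+u)+v(x-u)-2v(x)}{\sqrt{p\vee q}}\,dg(p)\,dg(q),\\
\sqrt x\,V(x)&=\iint_{\{p\vee q\ge\eta\}}\big[e(x)-c(x)-c(x-u)\big]\,dg(p)\,dg(q),
\end{align*}
and $\Gamma$ is the image under $(x,y,z)\mapsto x_*$ of the measure $W\,dg\,dg\,dg$, restricted to the triples with at most one entry below $\eta$. The measure $\Gamma$ is finite and $V$ is bounded, uniformly in $t$. Moreover,
\begin{equation}\label{Dsmall}
\iint_{\{0<p\vee q<\eta\}}\frac{u}{\sqrt{p\vee q}}\,dg\,dg\le M^2\sqrt\eta .
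\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be supported in $(\delta/2,\infty)$. The quadratic term is given by \eqref{quad}. On the triples with at most one entry below $\eta$ we have $W\le1/\eta$, so the four terms of $\cK[\psi]$ can be integrated separately. The term $\psi(x_*)$ gives $\Gamma$. The other three give $Vg$, by \eqref{Wc} and symmetrization in $p,q$.

Consider now a triple with two entries $p,q<\eta$, and call the remaining entry $X$. If $X\le3\eta$, all four energies are below $4\eta$ and $\cK[\psi]=0$. Let $X>3\eta$. Then $W(X,p,q)=0$, while
\[
\cK[\psi](p,X,q)=\cK[\psi](p,q,X)=\frac{\psi(X+q-p)-\psi(X)}{\sqrt{(p\vee q)X}}
\]
if $p\vee q>0$; these terms vanish if $p=q=0$. Symmetrizing in $p,q$ we obtain $\int\cD\psi\,df$. Finally, \eqref{Dsmall} holds because $u\le p\vee q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{floor}]
Let $f_a(t,x)$ be the density of the absolutely continuous part of $f_t$, and put $\phi(t,x)=A(t)\varphi_s(x)$. We must show that $f_a\ge\phi$.

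If $A$ satisfies the hypotheses, so does $\theta A$ for $0<\theta<1$. The sets $\{(t,x):f_a=\theta\phi>0\}$ are disjoint, so all but countably many of them are null. We may therefore assume that $\{f_a=\phi>0\}$ is null, and let $\theta\to1$ at the end.

Fix $\delta<s/4$ and $\eta\le\delta/8$. Take $\zeta$ Lipschitz as in Lemma \ref{Blem}(b), and set
\[
\chi=\zeta\varphi_s,\qquad \cU_t=\{x:f_a(t,x)<\phi(t,x)\},\qquad
\Omega(t)=\int\chi\sqrt x\,(\phi-f_a)_+\,dx .
\]
Notice that $\cU_t\subset(0,s)$ and $\Omega(t_1)=0$. Below, $C_\delta$ denotes constants which may depend on $\delta,s,M,A,t_2-t_1$, but not on $\eta$ or on the mollification parameter.

\emph{Step 1. An inequality of Kato type.} We claim that
\begin{equation}\label{kato}
\Omega(t)\le\int_{t_1}^t\!\int_{\cU_{t'}}\chi\,\big(\sqrt x\,\partial_t\phi-R_a\big)\,dx\,dt'+C_\delta\sqrt\eta,
\end{equation}
where $R_a$ is the density of the absolutely continuous part of $R$.

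Let $j_\varepsilon$ be a standard even mollifier supported in $[-\varepsilon,\varepsilon]$, with $\varepsilon<\eta$. A subscript $\varepsilon$ on $g,f,R$ denotes convolution with $j_\varepsilon$. For $x\ge\delta$, the function $g_\varepsilon(t,x)$ is Lipschitz in $t$, and \eqref{away} gives $\partial_tg_\varepsilon=\cD f_\varepsilon+R_\varepsilon$. Put $v=\phi-g_\varepsilon/\sqrt x$. Then
\begin{equation}\label{moll}
\frac d{dt}\int\chi\sqrt x\,v_+\,dx=\int_{\{v>0\}}\chi\,\big(\sqrt x\,\partial_t\phi-\cD f_\varepsilon-R_\varepsilon\big)\,dx .
\end{equation}
We have $f_\varepsilon=\phi-v+\rho$, where
\[
\rho(x)=\int j_\varepsilon(x-y)\big(y^{-1/2}-x^{-1/2}\big)\,dg(y).
\]
Since $\int|y\,j_\varepsilon'(y)|\,dy$ does not depend on $\varepsilon$, the derivative of $\rho$ is bounded by $C_\delta$ in $L^1(\delta/2,\infty)$. By \eqref{Dsmall}, $\int\chi\,|\cD(\phi+\rho)|\,dx\le C_\delta\sqrt\eta$. Also $\one_{v>0}\cD v\le\cD v_+$, and
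\[
\int\chi\,\cD v_+\,dx=\int v_+\,\cD\chi\,dx\le C_\delta\sqrt\eta,
\]
because $\chi$ is Lipschitz and $v_+\le\phi$. So the term $-\cD f_\varepsilon$ contributes at most $C_\delta\sqrt\eta$ to \eqref{moll}.

We now integrate \eqref{moll} in time and let $\varepsilon\to0$. By Lebesgue's differentiation theorem, $v\to\phi-f_a$ and $\one_{v>0}\to\one_{\cU_t}$ almost everywhere. Write $R=R^+-R^-$, with $R^-=(V_-+L)g$ and $R^+\ge0$. On $\{v>0\}$ the function $R^-_\varepsilon$ is bounded by a multiple of $g_\varepsilon\le\sqrt x\,\phi$, uniformly in $\varepsilon$. We can thus use dominated convergence for $R_\varepsilon^-$ and Fatou's lemma for $R_\varepsilon^+$. This proves \eqref{kato}.

\emph{Step 2. A lower bound for $R_a$.} Fix $t$, and decompose
\[
g=\tilde\ell+h,\qquad \tilde\ell=\sqrt x\,\ell\,dx,\qquad \ell=\one_{x\ge\eta}\min\{f_a,\phi\}.
\]
Then $0\le h\le g$, and $h=g$ on $[s,\infty)$. Define
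\[
\cB=\iint_{\{p\vee q\ge\eta\}}\cB_{pq}\,dh(p)\,dh(q),\qquad k=8A\sqrt s\,g([0,2s])+L_0 .
\]
We claim that
\begin{equation}\label{Ra}
R_a\ge\cB\ell-k\sqrt x\,\ell+\sqrt x\,P(t,s)\qquad\text{a.e.\ in }\cU_t\cap(\delta,s).
\end{equation}

In $\Gamma$ we keep only the two terms in which the second or the third factor is $\tilde\ell$, while the other two factors are $h$ and satisfy $p\vee q\ge\eta$. By \eqref{Wc}, these terms form an absolutely continuous measure with density
\[
\iint_{\{p\vee q\ge\eta\}}\big[c(x)\ell(x+u)+c(x-u)\ell(x-u)\big]\,dh(p)\,dh(q).
\]
On $\cU_t\cap(\delta,s)$ we have $f_a=\ell$, so the density of $Vg$ there is $\sqrt x\,V\ell$. The part of $\sqrt x\,V\ell$ which comes from $h\otimes h$, added to the last display, is exactly $\cB\ell$.

To estimate the rest of $V$, notice that $e(x)-c(x)-c(x-u)$ vanishes for $x<u$, and is always at least $-2c(x)$. Moreover $0\le g\otimes g-h\otimes h\le g\otimes\tilde\ell+\tilde\ell\otimes g$, and $\sqrt q\,c\le1$. Hence, for $x<s$, the rest of $\sqrt x\,V$ is at least
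\[
-4\int dg(p)\int_{\{|q-p|\le x\}}\ell(q)\,dq\ge-8Ax\,g([0,2s])\ge-8A\sqrt s\,g([0,2s])\sqrt x .
\]
Finally, let $0<x<s$. Then $L(x)\le L_0$. Also $W(x,y,z)=(yz)^{-1/2}$ for $y,z\ge s$, so $G(x)\ge\sqrt x\,P(t,s)$. This proves \eqref{Ra}.

\emph{Step 3. Conclusion.} Lemma \ref{Blem}(a) gives $\cB\varphi_s\ge\frac13P\sqrt x\,\varphi_s$ at all points of $(0,s)$ which are not atoms of $g$. Apply Lemma \ref{Blem}(b) with $\cU=\cU_t\cup(0,\eta)$, and recall that $\zeta=0$ on $(0,\eta)$. We get
\[
\int_{\cU_t}\chi\,\cB\ell\,dx\ge\frac P3\int_{\cU_t}\chi\sqrt x\,\ell\,dx-AM^2\sqrt{2\delta}.
\]
By \eqref{ode}, $\partial_t\phi\le(P/3-k)\phi+P$. Together with \eqref{Ra} this yields
\begin{align*}
\int_{\cU_t}\chi\big(\sqrt x\,\partial_t\phi-R_a\big)\,dx
&\le\Big(\frac P3-k\Big)\int_{\cU_t}\chi\sqrt x\,(\phi-\ell)\,dx+AM^2\sqrt{2\delta}\\
&\le\frac{M^2}s\,\Omega(t)+AM^2\sqrt{2\delta}.
\end{align*}
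We insert this in \eqref{kato} and let $\eta\to0$. Gronwall's lemma gives $\Omega(t)\le C\sqrt\delta$, with $C$ independent of $\delta$. Letting $\delta\to0$ we obtain $f_a(t,\cdot)\ge\phi(t,\cdot)$ a.e., for every $t\in[t_1,t_2]$.
\end{proof}

\section{Decay of the oscillation.}

Fix $T\ge t_0$, and define
\[
w(t,r)=m(t,r)-L_0M(T-t),\qquad 0\le t\le T,\quad 0\le r\le1 .
\]
This function is nondecreasing in $r$, and continuous at $r=0$. By \eqref{low} it is nondecreasing in $t$.

We will use a large absolute constant $\Lambda$, on which finitely many requirements are made below. In terms of it we set
\[
\varepsilon_0=\frac{e^{-360}}{8\Lambda},
\]
and choose $a\ge1$ such that
\begin{equation}\label{a}
(1-\varepsilon_0)^a\Lambda^{10}\le\tfrac14 .
\end{equation}
Let
\[
s_0=\min\Big\{1,\ 2M,\ \frac{(2M)^3}{L_0M+3M^2},\ M^2t_0\Big\}.
\]
To a triple $(s,\Delta,b)$, with $s>0$, $0<\Delta\le2M$ and $b\in\mathbb R$, we associate the numbers
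\begin{equation}\label{par}
\mu=b_++\Delta,\qquad \tau=\frac{\Lambda^{-4}s}{\mu\Delta},\qquad N=\Big(\frac\Delta{2M}\Big)^a\Big(\frac{s_0}s\Big)^2 .
\end{equation}

\begin{definition}\label{adm}
The triple $(s,\Delta,b)$ is \emph{admissible} if $\tau\le T$ and the following hold.
\begin{itemize}
\item[(i)] $s\le\min\{1,\ \Delta,\ \Delta^3/(L_0M+3M^2)\}$.
\item[(ii)] $b\le w\le b+\Delta$ on $[T-\tau,T]\times[0,s]$.
\item[(iii)] $\int_{(s/2,\infty)}x^{-1/2}\,dg_t\le4\Delta/\sqrt s$ for $t\in[T-\tau,T]$.
\item[(iv)] $N\le\Delta s^{-3/2}$.
\item[(v)] If $b<\Delta$, then $g_{T-\tau}$ has a floor $((N-1)_+,s)$.
\end{itemize}
\end{definition}

Condition (iv) contains the H\"older estimate. Condition (v) is what allows us to propagate it. The main result of this Section is the following.

\begin{proposition}\label{step}
If $(s,\Delta,b)$ is admissible, there is an admissible triple $(s',\Delta',b')$ with $s'\le\Lambda^{-5}s$, $\Delta/2\le\Delta'\le\Delta$ and $\tau'\le\tau/2$.
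\end{proposition}

For the rest of the Section we fix an admissible triple, and write
\[
I=[T-\tau,T],\qquad \sigma=\Lambda^{-4}s,\qquad \lambda=\Lambda^{-5}s .
\]
From (i) and $\mu\ge\Delta$ we get
\begin{equation}\label{small}
(L_0M+3M^2)\tau\le\Lambda^{-4}\Delta,\qquad L_0\tau\le2\Lambda^{-4}.
\end{equation}
Hence (ii) gives $m(t,s)\le2\mu$ and $m(t,s)-n(t)\le\Delta$ for $t\in I$. Since $\varphi_s\ge1/2$ on $[0,s/2]$, it follows that
\begin{equation}\label{mass}
n(t)\ge b,\qquad g_t([0,s/2])\le4\mu,\qquad g_t((0,s/2])\le2\Delta\qquad(t\in I).
\end{equation}

We first record that low floors survive during $I$.

\begin{lemma}\label{pers}
Let $r\le s/4$ and $A\sqrt r\le\Delta/s$. If $g_{t'}$ has a floor $(A,r)$ for some $t'\in I$, then $g_t$ has a floor $(A/2,r)$ for all $t\in[t',T]$. In particular, if $b<\Delta$,
\begin{equation}\label{old}
g_t\text{ has a floor }\big(\tfrac12(N-1)_+,\,s/4\big)\text{ for all }t\in I .
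\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mass} and \eqref{small},
\[
8A\sqrt r\,g_t([0,2r])+L_0\le\frac{32\mu\Delta}s+L_0\le\frac{34\Lambda^{-4}}\tau\le\frac1{2\tau}.
\]
So Proposition \ref{floor} applies to $Ae^{-(t-t')/(2\tau)}$, which is at least $A/2$. The last assertion follows from (iv) and (v).
\end{proof}

The next Lemma treats the case in which little mass has reached the scale $\lambda$ at the time $T-\tau$.

\begin{lemma}\label{top}
If $w(T-\tau,\lambda)\le b+\Delta/2$, then $w(T,\sigma)\le b+(1-\varepsilon_0)\Delta$.
\end{lemma}

\begin{proof}
Let $D(t)=b+\Delta-w(t,\sigma)\ge0$. Since $r\,m(t,r)=\int(r-x)_+\,dg_t$ is convex in $r$, the function $r\,(b+\Delta-w(T-\tau,r))$ is concave. It is at least $\lambda\Delta/2$ at $r=\lambda$, and it is nonnegative at $r=s$. Its value at $r=\sigma$ is therefore at least $\lambda\Delta/4$, that is,
\begin{equation}\label{D0}
D(T-\tau)\ge\frac\Delta{4\Lambda}.
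\end{equation}

We now use \eqref{up} at the scale $\sigma$. We have $\varphi_s-\varphi_\sigma\ge1/4$ on $(\sigma/2,s/2]$, whence
\[
g_t((\sigma/2,s/2])\le4\big(w(t,s)-w(t,\sigma)\big)\le4D(t).
\]
By (iii), the energies above $s/2$ contribute at most $4\Lambda^{-2}\Delta\le\Delta$ to each of $B_0,B_1,B_2$. With \eqref{mass} we obtain
\[
B_0\le5\mu,\qquad B_1\le3\Delta,\qquad B_2\le6D+4\Lambda^{-2}\Delta .
\]
As $\mu\Delta/\sigma=1/\tau$, the inequalities \eqref{up} and \eqref{small} give
\[
-\tau D'\le360\,D+241\,\Lambda^{-2}\Delta\qquad\text{a.e.\ in }I .
\]
Using \eqref{D0}, we find $D(T)\ge e^{-360}\Delta/(4\Lambda)-241\Lambda^{-2}\Delta\ge\varepsilon_0\Delta$ if $\Lambda$ is large.
\end{proof}

In the other case we follow the mass through a sequence of scales. For $i\ge0$ put
\[
\lambda_i=2^{-i}\lambda,\qquad \delta_i=\frac{2^{-i/10}}{200},\qquad r_i=\delta_i\lambda_i,\qquad \tau_i=\frac{2^{-i/5}\tau}{20}.
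\]
Let $T_0=T-\tau$ and $T_{i+1}=T_i+\tau_i$. Then $3\sum\delta_i\le1/4$, and $T_i\le T-\tau/2$ for all $i$. We say that the mass \emph{stalls at the level $i$} if
\begin{equation}\label{stall}
g_t([r_i,\lambda_i])>\delta_i\Delta\qquad\text{for all }t\in[T_i,T_{i+1}].
\end{equation}

\begin{lemma}\label{bottom}
Suppose that $w(T-\tau,\lambda)>b+\Delta/2$, and that the mass does not stall at any level. Then $w(T-\tau/2,0)\ge b+\Delta/4$.
\end{lemma}

\begin{proof}
For each $i$ there is $t\in[T_i,T_{i+1}]$ with $g_t([r_i,\lambda_i])\le\delta_i\Delta$. The function $\varphi_{\lambda_i}-\varphi_{\lambda_{i+1}}$ is at most $x/\lambda_i$, and it vanishes for $x\ge\lambda_i$. By \eqref{mass},
\[
w(t,\lambda_i)-w(t,\lambda_{i+1})\le\delta_i\,g_t((0,r_i))+g_t([r_i,\lambda_i])\le3\delta_i\Delta .
\]
Monotonicity in time gives $w(T_{i+1},\lambda_{i+1})\ge w(T_i,\lambda_i)-3\delta_i\Delta$. Adding these inequalities, we get $w(T-\tau/2,\lambda_i)\ge b+\Delta/4$ for all $i$. It remains to let $i\to\infty$.
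\end{proof}

A stall does not reduce the oscillation. It raises the floor instead, by a factor much larger than the change of scale.

\begin{lemma}\label{gain}
Suppose that the mass stalls at the level $i$, and let $\varrho=s/r_i$. Then $b<\Delta$. Moreover, at the time $T_i+\tau_i/2$ the solution has a floor $(\bar A,r_i)$ with
\begin{equation}\label{gained}
2\varrho^3N\le1+\bar A\le\Delta r_i^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{stall} and \eqref{CS}, for $t\in[T_i,T_{i+1}]$ we have
\[
P(t,r_i)\ge P_i:=\frac{\delta_i^3\Delta^2}{4\lambda_i}.
\]
Since $\tau=\Lambda\lambda/(\mu\Delta)$,
\begin{equation}\label{Z}
P_i\tau_i=\frac\Delta\mu\,Z_i,\qquad Z_i=\frac{\delta_0^3}{80}\,\Lambda\,2^{i/2}.
\end{equation}
By (ii), $w(\cdot,r_i)$ increases by at most $\Delta$ during $I$. Hence \eqref{low} implies
\begin{equation}\label{seed}
\frac1{\tau_i}\int_{T_i}^{T_{i+1}}g_t([0,r_i/2])\,dt\le\frac{4\Delta}{P_i\tau_i}=\frac{4\mu}{Z_i}.
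\end{equation}
If $b\ge\Delta$, the integrand is at least $n(t)\ge b\ge\mu/2$. This contradicts \eqref{seed} for large $\Lambda$. Therefore $b<\Delta$, and so $\mu<2\Delta$ and $P_i\tau_i\ge Z_i/2$.

Define
\[
A_1=\tfrac12(N-1)_+,\qquad A_*=\frac{P_i}{384\,\mu\sqrt{r_i}},\qquad
A(t)=\min\Big\{A_*,\ (1+A_1)e^{P_i(t-T_i)/6}-1\Big\}.
\]
By \eqref{mass}, $8A\sqrt{r_i}\,g_t([0,2r_i])\le P_i/12$. By \eqref{small} and \eqref{Z}, also $L_0\le P_i/12$ if $\Lambda$ is large. The right-hand side of \eqref{ode}, at the scale $r_i$, is then at least $P_i(A+1)/6\ge A'$. By \eqref{old}, $g_{T_i}$ has a floor $(A(T_i),r_i)$. Proposition \ref{floor} shows that $g_t$ has a floor $(A(t),r_i)$ for all $t\in[T_i,T_{i+1}]$.

Let $\bar A=A(T_i+\tau_i/2)$. We claim that $\bar A<A_*$. Notice that
\begin{equation}\label{Astar}
\frac{\delta_i^4\Delta}{3072}\le A_*r_i^{3/2}=\frac{\delta_i^4\Delta^2}{1536\,\mu}\le\frac\Delta2 .
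\end{equation}
If $\bar A=A_*$, then $A(t)=A_*$ on the second half of $[T_i,T_{i+1}]$, and there $g_t([0,r_i/2])\ge A_*r_i^{3/2}/9$. By \eqref{seed} and \eqref{Astar}, $\delta_i^4Z_i$ would be bounded by an absolute constant. But $\delta_i^4Z_i=\delta_0^7\Lambda2^{i/10}/80$, so this is impossible for large $\Lambda$.

It follows that
\[
1+\bar A=(1+A_1)e^{P_i\tau_i/12}\ge\tfrac12Ne^{Z_i/24}.
\]
Now $\varrho=200\,\Lambda^5\,2^{11i/10}$. If $\Lambda$ is large, \eqref{Z} shows that $e^{Z_i/24}\ge4\varrho^3$ for all $i\ge0$. This proves the first inequality in \eqref{gained}. The second follows from \eqref{Astar}, since $r_i^{3/2}\le s/2\le\Delta/2$ by (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
At least one of the Lemmas \ref{top}, \ref{bottom} and \ref{gain} applies. We choose one that does, and define the new triple by
\[
(s',\Delta',b')=\begin{cases}
\big(\lambda,\ (1-\varepsilon_0)\Delta,\ b\big)&\text{in the case of Lemma \ref{top}},\\
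\big(\lambda,\ (1-\varepsilon_0)\Delta,\ b+\varepsilon_0\Delta\big)&\text{in the case of Lemma \ref{bottom}},\\
\big(r_i,\ \Delta,\ b\big)&\text{in the case of Lemma \ref{gain}}.
\end{cases}
\]
In all cases $s'\le\Lambda^{-5}s$, $\Delta'\ge3\Delta/4$ and $\mu'\ge3\mu/4$. Hence (i) holds for the new triple, and $\tau'\le\tau/2$. Condition (ii) follows from the monotonicity of $w$ and, in the first two cases, from the corresponding Lemma. For (iii), we use \eqref{mass} and the old condition (iii):
\[
\int_{(s'/2,\infty)}x^{-1/2}\,dg_t\le2\Delta\sqrt{2/s'}+\frac{4\Delta}{\sqrt s}\le\frac{3\Delta}{\sqrt{s'}}\le\frac{4\Delta'}{\sqrt{s'}} .
\]

It remains to check (iv) and (v). In the first two cases, \eqref{a} gives $N'\le N/4$, and (iv) follows. If $b'<\Delta'$, then $b<\Delta$. Since $(N'-1)_+\le\frac12(N-1)_+$, condition (v) follows from \eqref{old}.

In the third case $N'=\varrho^2N$, and \eqref{gained} reads
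\[
2\varrho N'\le1+\bar A\le\Delta(s')^{-3/2}.
\]
This gives (iv). It also shows that $\bar A\ge2(N'-1)_+$ and that $2N'\sqrt{s'}\le\Delta/s$. We can thus apply Lemma \ref{pers} to the floor $(2(N'-1)_+,s')$ at the time $T_i+\tau_i/2\le T-\tau'$. This gives (v).
\end{proof}

\section{End of the Proof of Theorem \ref{main}.}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T\ge t_0$. The triple $(s_0,2M,-M)$ is admissible. Indeed, for this triple $\mu=2M$, $N=1$ and $\tau\le t_0$. Condition (i) holds by the choice of $s_0$, and it implies (iv). By \eqref{small}, which uses only (i), we have $-M\le w\le M$ on the cylinder, and this is (ii). Condition (iii) holds because the total mass is $M$, and (v) is empty.

Proposition \ref{step} gives a sequence of admissible triples $(s_k,\Delta_k,b_k)$. We write $\tau^{(k)}$ for the associated lengths of time. Both $s_k$ and $\tau^{(k)}$ decrease to zero. Condition (iv) and $\Delta_k\le2M$ imply
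\[
\Big(\frac{\Delta_k}{2M}\Big)^a\le\frac{2M}{s_0^2}\,s_k^{1/2}.
\]
Let $\kappa=1/(2a)$, which is an absolute constant. Denoting by $C$ constants which depend only on $M,E,t_0$, we obtain
\begin{equation}\label{rate}
\Delta_k\le2\Delta_{k+1}\le Cs_{k+1}^\kappa .
\end{equation}

Let $0<s\le s_0/2$, and choose $k$ with $s_{k+1}<2s\le s_k$. By \eqref{mass} and \eqref{rate},
\[
g_T((0,s])\le2\Delta_k\le Cs^\kappa .
\]
For $s>s_0/2$ the same bound follows from $g_T((0,s])\le M$. This proves \eqref{A}.

Let $0<T-t\le\tau^{(0)}$, and choose $k$ with $\tau^{(k+1)}<T-t\le\tau^{(k)}$. By (ii),
\[
|n(T)-n(t)|\le\Delta_k+L_0M(T-t).
\]
Condition (ii) also gives $b_{k+1}\le M$. So \eqref{par} yields $s_{k+1}\le6M^2\Lambda^4\tau^{(k+1)}$, and \eqref{rate} gives $\Delta_k\le C(T-t)^\kappa$. For $T-t>\tau^{(0)}$ we use $0\le n\le M$. This proves \eqref{B}.
\end{proof}

\section{Blow-up and condensation.}

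\begin{proof}[Proof of Theorem \ref{blow}]
We apply Theorem \ref{main} with $t_0=T/2$. For $t<T$ the measure $g_t$ is absolutely continuous, so $n(t)=0$. By \eqref{B}, $n(T)=0$ and $n(t)\le C(t-T)^\kappa$ for $t\ge T$. The bound for $g_t([0,s])$ is then \eqref{A}. If $g_T\ge c\,x^{1/2-\nu}\,dx$ near the origin, then $\nu<3/2$ and $s^{3/2-\nu}\le Cs^\kappa$ for small $s$. Hence $\nu\le3/2-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
By \eqref{A}, every weak solution with mass $M$ and energy at most $E$ satisfies
\begin{equation}\label{last}
0\le\int\varphi_s\,dg_t-g_t(\{0\})\le Cs^\kappa\qquad(t\ge t_0).
\end{equation}
For fixed $s$ the integral is continuous under weak convergence. For any finite measure, it tends to the mass at the origin as $s\to0$. Passing to the limit first in $k$ and then in $s$, we obtain (b) and the pointwise convergence in (a). The latter is locally uniform by \eqref{B}. Finally, \eqref{low} gives
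\[
m(t,s)\ge e^{-L_0t}m(0,s)\ge\tfrac12e^{-L_0t}g_0([0,s/2]),
\]
and (c) follows from \eqref{last}.
\end{proof}

\begin{remark}
Theorem \ref{main} contains the last step of the earlier proofs of blow up and condensation. If a supercritical mild solution were global, \cite[Proposition 8.1]{EV2} would give $m_*>0$ such that $\limsup_{t\to\infty}g_t([0,R])\ge m_*$ for all small $R$. Since $n\equiv0$ for such a solution, this contradicts \eqref{A}. Similarly, by Theorem \ref{stab}(b), a weak solution which converges weakly to an equilibrium with a condensate has $n(t)>0$ for all large $t$, and $n(t)$ converges to the equilibrium value. These conclusions are known \cite{EV2,CL1,LL}; here they follow from a single a priori estimate.
\end{remark}

\end{document}
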